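\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\essosc}{ess\,osc}

\title[The sharp range of H\"older regularity]{The sharp range of H\"older regularity
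for signed solutions to the prototype doubly nonlinear equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all locally bounded, possibly sign-changing weak solutions to
\[
\partial_t\big(|u|^{q-1}u\big)-\Delta_pu=0,\qquad p>1,\quad q>0,
\]
in $N$ space dimensions are locally H\"older continuous if and only if
\[
(p-2)(q+1-p)(N-p)_+<p(p-1)^2 .
\]
This range is strictly larger than the one that is optimal for measurable coefficients.
The H\"older estimate persists when the ellipticity ratio is close to one, and hence for
continuous coefficients. The main tool is a differential Harnack inequality for bounded
solutions, which leads to a Liouville theorem in the same sharp range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

The purpose of this paper is to find all $p>1$ and $q>0$ for which the bounded solutions to
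\begin{equation}\label{proto}
\partial_t\big(|u|^{q-1}u\big)-\dvg\big(|Du|^{p-2}Du\big)=0\quad\text{weakly in }E_T
\end{equation}
are continuous. Here $E\subset\R^N$ is open and $E_T=E\times(0,T]$. Along with
\eqref{proto} we study
\begin{equation}\label{gen}
\partial_t\big(|u|^{q-1}u\big)-\dvg\bA(x,t,u,Du)=0\quad\text{weakly in }E_T,
\end{equation}
for Carath\'eodory vector fields that satisfy, with constants $0<C_o\le C_1$,
\begin{equation}\label{struct}
\bA(x,t,u,\zeta)\cdot\zeta\ge C_o|\zeta|^p,\qquad |\bA(x,t,u,\zeta)|\le C_1|\zeta|^{p-1}.
\end{equation}

B\"ogelein, Duzaar, Liao and Sch\"atzler \cite{BDLS} proved H\"older continuity for $p>2$ and
$0<q<p-1$. The papers \cite{BDL} and \cite{LS} cover the cases $q=p-1$ and $p<2$, $q>p-1$.
The difficulty lies in the two \emph{mixed regimes}, of fast and of slow diffusion:
\[
\text{(F)}\quad p>2,\ \ q>p-1;\qquad\qquad\text{(S)}\quad 1<p<2,\ \ 0<q<p-1 .
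\]
We show that continuity for \eqref{proto} is decided by the single condition
\begin{equation}\label{range}
(p-2)(q+1-p)(N-p)_+<p(p-1)^2 .
\end{equation}
It always holds outside the mixed regimes. Inside them it says that $N<n$, where
\begin{equation}\label{defn}
n:=p+\frac{p(p-1)^2}{(p-2)(q+1-p)} .
\end{equation}

\subsection{Interior Regularity}
For $u\in L^\infty(E_T)$ let $M=\|u\|_{\infty,E_T}$, and let $\Gamma$ denote the parabolic
boundary of $E_T$. As in \cite{BDLS}, for compact $\mathcal K\subset E_T$ put
\[
\dist_p(\mathcal K;\Gamma):=\inf_{(x,t)\in\mathcal K,\ (y,s)\in\Gamma}
\Big\{|x-y|+M^{\frac{p-q-1}p}|t-s|^{\frac1p}\Big\}.
\]

\begin{theorem}\label{T:holder}
Let $N\ge1$, $p>1$ and $q>0$ satisfy \eqref{range}. There exist $\lambda_*>1$ and
$\alpha\in(0,1)$, depending only on $N,p,q$, with the following property. If
$C_1\le\lambda_*C_o$, then every bounded local weak solution $u$ to
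\eqref{gen}--\eqref{struct} is locally H\"older continuous in $E_T$. Moreover, with
$C=C(N,p,q,C_o)$,
\begin{equation}\label{holder}
|u(x_1,t_1)-u(x_2,t_2)|\le CM
\bigg(\frac{|x_1-x_2|+M^{\frac{p-q-1}p}|t_1-t_2|^{\frac1p}}{\dist_p(\mathcal K;\Gamma)}\bigg)^{\alpha}
\end{equation}
whenever $\mathcal K\subset E_T$ is compact and contains $(x_1,t_1)$ and $(x_2,t_2)$.
In particular, this applies to \eqref{proto}.
\end{theorem}

The range cannot be enlarged.

\begin{theorem}\label{T:counter}
If \eqref{range} fails, then \eqref{proto} has a local weak solution $0\le u\le1$ in
$\R^N\times\R$ whose essential oscillation on $B_R\times(-R^p,0]$ equals $1$ for every $R>0$.
\end{theorem}

\begin{remark}
By localization, Theorem~\ref{T:holder} gives the local H\"older continuity of locally bounded
solutions when $\bA=a(x,t)|Du|^{p-2}Du$ with $a$ positive and continuous.
\end{remark}

\subsection{Ancient Solutions}
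We derive Theorem~\ref{T:holder} from a Liouville theorem. By Theorem~\ref{T:counter}, its
range is also sharp.

\begin{theorem}\label{T:liouville}
If \eqref{range} holds, then every bounded local weak solution to \eqref{proto} in
$\R^N\times(-\infty,0]$ is constant.
\end{theorem}

\subsection{Novelty and Significance}
The mixed regimes have been understood only recently. For the general class
\eqref{gen}--\eqref{struct}, H\"older continuity holds there if
\begin{equation}\label{old}
q(N-p)\le N(p-1)\ \text{ in case (F)},\qquad p\ge\tfrac{2N}{N+1}\ \text{ in case (S)}.
\end{equation}
With strict inequalities and for non-negative solutions, this is due to Gianazza and Jesus in
case (F) (see the account in \cite{CHKL}), and to Ciani, Henriques, Savchenko, Skrypnik and
Yevgenieva \cite{CHSSY}. Skrypnik \cite{Skr} treated signed solutions.

The closest work is that of Cassanello, Henriques, Kurki Sch\"atzler and Liao \cite{CHKL}.
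They settle the cases of equality in \eqref{old}. Whenever \eqref{old} fails, they construct a
bounded discontinuous solution for a suitable measurable coefficient $a(x,t)$. For the prototype
they give explicit discontinuous solutions on two curves \cite[(1.9), (1.10)]{CHKL}, which in our
notation are the set $N=n$. These results do not decide the behavior of \eqref{proto} between
the thresholds \eqref{old} and those curves, nor beyond the curves.

Theorem~\ref{T:holder} proves regularity in the whole first region, and
Theorem~\ref{T:counter} disproves it in the whole second one. For example, if $N=4$ and $p=3$,
the known range $q\le8$ becomes $q<14$. If $N=2$ and $p=\frac54$, the known range
$q\ge\frac14$ becomes $q>\frac19$. Together with \cite{CHKL}, we obtain a trichotomy in the
mixed regimes:
\begin{itemize}
\item under \eqref{old}, continuity holds for every ratio $C_1/C_o$;
\item if \eqref{old} fails and $N<n$, it holds for ratios close to one and fails for large ratios;
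\item if $N\ge n$, it fails even for the prototype.
\end{itemize}
Thus a restriction on $C_1/C_o$ is necessary in all the new cases of Theorem~\ref{T:holder}.
Our constants come from a compactness argument, and we do not find the best $\lambda_*$ or
$\alpha$.

Because of the examples in \cite{CHKL}, no argument that is insensitive to $C_1/C_o$ can pass
\eqref{old}. We use instead a pointwise inequality for the pressure $v=u^{(p-1-q)/(p-1)}$
(Proposition~\ref{P:LY}). It belongs to the tradition of Aronson--B\'enilan \cite{AB},
Li--Yau \cite{LY} and Esteban--V\'azquez \cite{EV}; see also \cite{AHS}. The classical
inequality bounds $\Delta_pv$ from below. In case (F) it requires \eqref{old}, and in case (S)
it is compatible with discontinuity. We add a gradient term whose weight, as in Hamilton's
estimate \cite{Ham}, takes the upper bound of the solution into account. With the right weight,
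the Bochner formula has a favorable sign precisely when $N<n$, though only where the inequality
is nearly true. We therefore move the pole of the weight in small steps.

\subsection{Notations and Definitions}
We write $\beta(u)=|u|^{q-1}u$, $\ba(\zeta)=|\zeta|^{p-2}\zeta$ and $p'=\frac p{p-1}$. The
ball of radius $R$ and the cube of edge $2R$ centered at the origin are $B_R$ and $K_R$, and
\[
Q_{R,T}=B_R\times(-T,0],\qquad Q_R=Q_{R,R^p},\qquad Q_\infty=\R^N\times(-\infty,0].
\]
Positive constants $c$ and $C$ may change from line to line.

We use the notion of solution from \cite{BDLS}. A local weak solution is a function
\[
u\in C\big(0,T;L^{q+1}_{\rm loc}(E)\big)\cap L^p_{\rm loc}\big(0,T;W^{1,p}_{\rm loc}(E)\big)
\]
that satisfies \eqref{gen} in the sense of distributions. For sub(super)-solutions, equality is
replaced by $\le$ $(\ge)$. The scaling
\begin{equation}\label{scale}
u\mapsto k^{-1}u\big(x_o+\varrho x,\ t_o+k^{q+1-p}\varrho^pt\big),\qquad k,\varrho>0,
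\end{equation}
preserves \eqref{proto}, as well as the class \eqref{gen}--\eqref{struct} with its constants.
With $\bar r=\max\{2,p,q+1\}$, for $a,b$ in a bounded interval we have
\begin{equation}\label{alg}
(\beta(b)-\beta(a))(b-a)\ge\int_a^b(y-a)\dd\beta(y)\ge c|b-a|^{\bar r}.
\end{equation}

\section{Energy Estimates and Compactness}

In this section $p>1$ and $q>0$ are arbitrary. We begin with a form of the well-known chain
rule, cf.\ \cite{AL,Otto}.

\begin{lemma}\label{L:chain}
Let $B$ be a ball and $I$ a bounded open interval. Let $u\in L^p(I;W^{1,p}(B))$ take values in
a compact interval $J$, and let $\partial_t\beta(u)=\dvg\bF$ with $\bF\in L^{p'}(B\times I)$.
Then $u\in C(\bar I;L^1(B))$.

Further, let $\Phi(x,t,z)$ be bounded on $B\times I\times J$, measurable in $x$, continuous in
$(t,z)$ and non-decreasing in $z$, with $\Phi(\cdot,\cdot,u)\in L^p(I;W^{1,p}_0(B))$. For a
measurable $k\colon B\to J$ set
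\[
P(x,t,z)=\int_{k(x)}^z\Phi(x,t,y)\dd\beta(y).
\]
Suppose that $P$ is uniformly Lipschitz in $t$ and that, for a.e.\ $(x,t)$, $P_t$ exists for
all $z$. Then $t\mapsto\int_BP(x,t,u)\dd x$ is absolutely continuous, and
\begin{equation}\label{chain}
\frac{\mathrm d}{\mathrm dt}\int_BP(x,t,u)\dd x
=\int_B\Big[P_t(x,t,u)-\bF\cdot D\big(\Phi(x,t,u)\big)\Big]\dd x .
\end{equation}
\end{lemma}

\begin{proof}
Suppressing $x$, for either sign of $h$ the monotonicity of $\Phi$ gives
\[
P(t,u(t+h))-P(t,u(t))\ge\Phi(t,u(t))\big[\beta(u(t+h))-\beta(u(t))\big].
\]
Multiply by $0\le\varphi\in C_c^\infty(I)$ and integrate. Shift the time variable in the first
term, and use $\beta(u(t+h))-\beta(u(t))=\dvg\int_t^{t+h}\bF$ on the right. Dividing by $h$
and letting $h\downarrow0$ and $h\uparrow0$ gives \eqref{chain} in $\mathcal D'(I)$.

Given a subinterval $I'$, choose a Lebesgue point $s\in I'$ of $t\mapsto u(t)\in L^1(B)$ at
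which $\|Du(s)\|_p^p$ is at most its mean over $I'$. Take $k=u(s)$ and
$\Phi=\zeta(x)(z-u(s))$, where $0\le\zeta\in C_c^\infty(B)$. By \eqref{alg}, for a.e.\ $t\in I'$,
\[
\int_B\zeta|u(t)-u(s)|^{\bar r}\dd x\le C\iint_{B\times I'}\big(1+|\bF|^{p'}+|Du|^p\big).
\]
The right side tends to zero uniformly with $|I'|$. As $u$ is bounded, it has a representative
in $C(\bar I;L^1(B))$, and the lemma follows.
\end{proof}

Let $|u|\le1$ solve \eqref{gen}--\eqref{struct} in a cylinder, let $|k|\le3$, and let
$0\le\zeta\le1$ vanish near the parabolic boundary. The energy estimate
\cite[Proposition~2.1]{BDLS} and \eqref{alg} imply
\begin{equation}\label{energy}
\sup_t\int\big[\zeta(u-k)_\pm\big]^{\bar r}\dd x+\iint\big|D[\zeta(u-k)_\pm]\big|^p
\le C\iint_{\{(u-k)_\pm>0\}}\big(|D\zeta|^p+|\zeta_t|\big).
\end{equation}

\begin{lemma}\label{L:compact}
Let $|u_j|\le1$ solve \eqref{gen} in a cylinder, with vector fields $\bA_j$ that satisfy
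\eqref{struct} with $C_o=1$ and $C_1=C_{1,j}\to1$. Then a subsequence converges a.e.\ to a
local weak solution of \eqref{proto}.
\end{lemma}

\begin{proof}
We follow \cite{AL}. By \eqref{energy}, $Du_j$ is locally bounded in $L^p$. Test the equation,
integrated over $(t,t+h)$, with $\zeta(x)(u_j(t+h)-u_j(t))$ and integrate in $t$. By
\eqref{alg}, $\iint|u_j(t+h)-u_j(t)|^{\bar r}\le Ch$ on compact sets. So, along a subsequence,
$u_j\to u$ a.e., and locally $Du_j\rightharpoonup Du$ in $L^p$ and
$\bF_j:=\bA_j(x,t,u_j,Du_j)\rightharpoonup\bF$ in $L^{p'}$. Moreover
$\partial_t\beta(u)=\dvg\bF$.

For $0\le\zeta\in C_c^\infty$, apply Lemma~\ref{L:chain} with $\Phi=\zeta z$ to $u_j$ and to $u$:
\[
\iint\zeta\,\bF_j\cdot Du_j=\iint\Big[\tfrac q{q+1}|u_j|^{q+1}\zeta_t-u_j\bF_j\cdot D\zeta\Big]
\longrightarrow\iint\zeta\,\bF\cdot Du .
\]
By \eqref{struct}, $|\bF_j-\ba(Du_j)|^2\le(C_{1,j}^2-1)|Du_j|^{2p-2}$. Hence
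\[
\iint\zeta\,\big(\ba(Du_j)-\ba(Du)\big)\cdot(Du_j-Du)\to0 .
\]
Thus $Du_j\to Du$ a.e.\ along a subsequence, and $\bF=\ba(Du)$. Continuity in time follows from
Lemma~\ref{L:chain}.
\end{proof}

\begin{lemma}\label{L:DG}
Let $|u_j|\le1$ solve equations \eqref{gen}--\eqref{struct} in $Q_2$ with fixed $C_o,C_1$. If
$u_j$ converges in measure to a constant $k$, then $\|u_j-k\|_{\infty,Q_1}\to0$.
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$ and let $Y_i=|\{\pm(u_j-k)>(2-2^{-i})\eps\}\cap Q_{1+2^{-i}}|$. Combine
\eqref{energy} with the embedding \cite[Chapter~I, Proposition~3.1]{DB},
\[
\iint|f|^{p\frac{N+\bar r}N}\le C\Big(\sup_t\int|f|^{\bar r}\dd x\Big)^{\frac pN}\iint|Df|^p ,
\]
valid for $f$ vanishing on the lateral boundary. This gives
$Y_{i+1}\le C_\eps b^iY_i^{1+p/N}$, with $C_\eps$ and $b$ independent of $j$. For large $j$,
$Y_0$ is so small that $Y_i\to0$. Then $|u_j-k|\le2\eps$ in $Q_1$.
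\end{proof}

\section{Preliminary Tools}

We need the following known results for \eqref{gen}--\eqref{struct} with $q=1$. The constants
depend on $N,p,C_o,C_1$, but not on $R$.

\begin{proposition}\label{P:known}
Let $q=1$. In {\rm(b)--(d)}, $U\ge0$ is a bounded weak super-solution in $Q_\infty$.
\begin{itemize}
\item[(a)] {\rm\cite[Chapters III, IV]{DB}} A weak solution $|U|\le1$ in $Q_R$ is locally
H\"older continuous, and $\essosc_{Q_\varrho}U\le C(\varrho/R)^{\alpha_1}$ for $\varrho\le R$,
with some $\alpha_1\in(0,1)$.
\item[(b)] {\rm\cite[Chapter 4, Propositions 4.1, 5.1]{DGV}} Let $p\ne2$. For each $k>0$ there
are $b,\delta,\eta>0$ such that $|\{U(\cdot,-bR^p)\ge k\}\cap K_R|\ge\frac12|K_R|$ implies
$U\ge\eta$ a.e.\ in $K_R\times(-\delta R^p,0]$.
\item[(c)] {\rm\cite[Lemma 3.2]{BDLS}} There is $\nu>0$ such that $U(\cdot,s)\ge k>0$ in $K_R$
implies $U\ge k/2$ a.e.\ in $K_{R/2}\times(s,s+\nu k^{2-p}R^p]$, provided this cylinder lies in
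$Q_\infty$.
\item[(d)] {\rm\cite{Tr68}} If $p=2$ and $\delta\in(0,1)$, the mean of $U$ over
$B_{2R}\times(-4R^2,-\delta R^2)$ is at most $C(\delta)$ times its essential infimum over
$Q_{R,\delta R^2/2}$.
\end{itemize}
\end{proposition}

These results apply to truncations. Let $u$ be a bounded solution to \eqref{proto}, with
$\mu^+=\essup u$ and $\mu^-=\essinf u$. By \cite[Lemma~A.1]{BDLS}, $\max\{u,k\}$ is a
sub-solution and $\min\{u,k\}$ is a super-solution. Let $\mu^-<k^\pm<\mu^+$ and set
\begin{equation}\label{trunc}
U^+=\beta(\mu^+)-\beta(\max\{u,k^+\}),\qquad U^-=\beta(\min\{u,k^-\})-\beta(\mu^-).
\end{equation}
If $0\notin[k^+,\mu^+]$, then $U^+$ is a non-negative super-solution to
$\partial_tU=\dvg(a(x,t)\ba(DU))$, with $a$ between two positive constants. The same holds for
$U^-$ if $0\notin[\mu^-,k^-]$. Both functions have essential infimum zero.

\begin{lemma}\label{L:smooth}
Let $u>0$ solve \eqref{proto} in an open set, with $u$ and $1/u$ locally bounded. Then $u$ and
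$Du$ are continuous, and $u$ is smooth in $\{Du\ne0\}$.
\end{lemma}

\begin{proof}
The function $U=u^q$ solves $\partial_tU=\dvg(a\,\ba(DU))$ with $a=(qu^{q-1})^{1-p}$. By
Proposition~\ref{P:known}(a), $U$ and $a$ are locally H\"older continuous. For every $p>1$,
bounded solutions to such an equation with a positive H\"older coefficient have a locally
H\"older continuous gradient \cite[Theorem~1.1]{BDGLS}. Near a point where $DU\ne0$, the
equation is uniformly parabolic and depends smoothly on $(U,DU)$. Classical theory \cite{LSU}
then gives smoothness.
\end{proof}

\section{Monotonicity in Time}

For semigroup solutions, the next statement would follow from the estimate of B\'enilan and
Crandall \cite{BC}. We have no uniqueness theorem in $\R^N$ at our disposal. Instead we compare
the solution with itself by doubling the time variable, a device we borrow from \cite{Otto}.

\begin{proposition}\label{P:mono}
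Let $0\le u\le1$ solve \eqref{proto} in $Q_\infty$. Then $u$ is non-increasing in $t$ in case
{\rm(F)}, and non-decreasing in $t$ in case {\rm(S)}.
\end{proposition}

\begin{proof}
Note that $q>1$ in case (F) and $q<1$ in case (S). Fix $T>0$ and $\eps,\eta\in(0,1)$. On the
triangle $\mathcal T=\{(t,s)\in(0,T)^2:(q-1)(t-s)>0\}$ define
\begin{gather*}
u_1=u(x,t-T),\qquad u_2=u(x,s-T),\qquad \psi=\eps+\frac1{q-1}\log\frac ts\ge\eps,\\
g=(u_1-u_2-\psi)_+,\qquad \mathcal D=\big(\ba(Du_1)-\ba(Du_2)\big)\cdot Dg\ge0,
\qquad\phi=e^{-\eta|x|}.
\end{gather*}
It suffices to show that $g=0$. Indeed, for $t,s\in(-T,0)$ with $(q-1)(t-s)>0$ we then have
$u(\cdot,t)\le u(\cdot,s)+\eps+\frac1{q-1}\log\frac{T+t}{T+s}$, and we let $T\to\infty$ and
$\eps\to0$.

Triple integrals below are over $\R^N\times\mathcal T$. By \eqref{energy}, the integral of
$|Du|^p$ over $B_1(y)\times(-T,0)$ is bounded uniformly in $y$. So $\phi$ may be used as a
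cutoff function, by approximation.

\emph{Step 1.} For fixed $s$, apply Lemma~\ref{L:chain} to $u_1$ with
$\Phi=\phi\,(z-u_2-\psi)_+$ and $k=0$. For fixed $t$, apply it to $u_2$ with
$\Phi=-\phi\,(u_1-\psi-z)_+$ and $k=1$. In both cases $P\ge0$. Moreover $P$, evaluated on the
solution, vanishes at the left endpoint of the section of $\mathcal T$. Indeed, this endpoint
lies either on the diagonal, where $u_1=u_2$, or on an axis, near which $\psi>1$. Integrating
and adding, we find
\begin{equation}\label{m1}
\iiint(\mathcal D+\mathcal J)\phi\le\eta\iiint g\,|\ba(Du_1)-\ba(Du_2)|\,\phi ,
\end{equation}
where
\begin{align*}
\mathcal J&=\psi_t\big[\beta(u_1)-\beta(u_1-g)\big]+\psi_s\big[\beta(u_2+g)-\beta(u_2)\big]\\
&=\frac q{q-1}\int_{u_2}^{u_2+g}\Big[\frac{(z+\psi)^{q-1}}t-\frac{z^{q-1}}s\Big]\dd z .
\end{align*}
Both terms are integrable, since $t$ and $s$ are comparable where $g>0$.

In the last integral $z+\psi\le1$, so $(z+\psi)/z\ge e^\psi$. The quotient of the two fractions
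equals $\big(\frac{z+\psi}ze^{\eps-\psi}\big)^{q-1}$. Hence the first fraction is the larger one
if $q>1$, and the second if $q<1$, in each case by a factor of at least $e^{|q-1|\eps}$. The
larger fraction is at least $\min\{\eps^{q-1},1\}/T$. Consequently
\begin{equation}\label{m2}
\mathcal J\ge c_og,\qquad c_o=c_o(q,\eps,T)>0 .
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{m3}
\iiint g\,|\ba(Du_1)-\ba(Du_2)|\,\phi\le C(p)\iiint(\mathcal D+g)\phi .
\end{equation}
In case (S) we have $|\ba(Du_1)-\ba(Du_2)|^{p'}\le C\mathcal D$ on $\{g>0\}$. Since $g\le1$,
Young's inequality gives \eqref{m3}.

In case (F), on $\{g>0\}$,
\begin{gather*}
|Du_1|^{p-2}|Dg|^2+|Dg|^p\le C\mathcal D,\\
|\ba(Du_1)-\ba(Du_2)|\le C\big(|Du_1|^{p-2}|Dg|+|Dg|^{p-1}\big).
\end{gather*}
Therefore $g|\ba(Du_1)-\ba(Du_2)|\le C(\mathcal D+g+g^2|Du_1|^p)$. To control the last term,
apply Lemma~\ref{L:chain} to $u_1$ with $\Phi=\phi\,z(z-u_2-\psi)_+^2$ and $k=0$. Now
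$P_t\le0$, because $\psi_t>0$. Thus $\iiint\ba(Du_1)\cdot D(u_1g^2\phi)\le0$, and
\begin{align*}
\iiint g^2|Du_1|^p\phi&\le\iiint|Du_1|^{p-1}\big(2g|Dg|+g^2\big)\phi\\
&\le\frac12\iiint g^2|Du_1|^p\phi+C\iiint(\mathcal D+g)\phi .
\end{align*}
This proves \eqref{m3}. For small $\eta$, \eqref{m1}--\eqref{m3} force $g=0$.
\end{proof}

\section{A Differential Harnack Inequality}

Throughout this section we assume (F) or (S), and $N<n$. Put
\[
\gamma=\frac{p-1}{p-1-q},\qquad\kappa=\gamma q=(p-1)(\gamma-1).
\]
In case (F) we have $\gamma<0$ and $\kappa<-1$. In case (S) we have $\gamma>1$ and $\kappa>0$.
From \eqref{defn},
\begin{equation}\label{ident}
p-2=-\frac pn(\kappa+1),\qquad\frac{\gamma(p-1)}{p-2}=-\frac{n-p}p .
\end{equation}
If $u>0$ solves \eqref{proto}, its \emph{pressure} $v(x,t)=u(x,q|\gamma|^{2-p}t)^{1/\gamma}$
solves
\begin{equation}\label{press}
v_t=v\Delta_pv+\kappa|Dv|^p .
\end{equation}
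We call $v$ \emph{admissible} in an open set if $u\le1$, $u$ is locally bounded away from zero,
and $v$ is non-decreasing in $t$. Then $v\ge1$ in case (F), and $0<v\le1$ in case (S). A point
is \emph{regular} if $Dv\ne0$ there. By Lemma~\ref{L:smooth}, $v$ and $Dv$ are continuous, and
$v$ is smooth near regular points.

Let $\bar v=\max\{v,1\}$. Let $\mathcal I=(0,1)$ in case (F), and $\mathcal I=(1,\infty)$ in
case (S). For $m\in\mathcal I$ the weight $\kappa/(m-v)$ is positive, and we define
\[
Z_m=\frac{\kappa}{m-v}\,|Dv|^p-\Delta_pv .
\]

\begin{proposition}\label{P:LY}
For each $m\in\mathcal I$ there is $\Lambda=\Lambda(N,p,q,m)$ with the following property. Let
$v$ be admissible in a neighborhood of the closure of $Q=(x_o,t_o)+Q_{R,T}$, and assume
\begin{equation}\label{intr}
T\sup_Q\bar v^{\,p-2}\le R^p .
\end{equation}
If $(x_o,t_o)$ is regular, then $Z_m(x_o,t_o)\le\Lambda/T$.
\end{proposition}

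\subsection{A Bochner Type Identity}
At regular points let $\mathbf e=Dv/|Dv|$, let $\ba$ stand for $\ba(Dv)$, and set
\begin{gather*}
\sA=|Dv|^{p-2}\big(\mathbb I+(p-2)\mathbf e\otimes\mathbf e\big),\qquad
\sS=\sA^{1/2}D^2v\,\sA^{1/2},\\
W=|Dv|^p,\qquad\Theta=\Delta_pv=\tr\sS,\qquad\sigma=\sS\mathbf e\cdot\mathbf e .
\end{gather*}
Matrices carry the Hilbert--Schmidt norm. We use the linear operators
\[
Lf=\dvg(\sA Df),\qquad\cM f=f_t-vLf-\big(2(p-1)+p\kappa\big)\ba\cdot Df .
\]

\begin{lemma}\label{L:bochner}
Let $\mu=\mu(v)$ be smooth, $h=\kappa+v\mu$ and $Z=\mu W-\Theta$. At regular points,
\begin{equation}\label{vZ}
vZ=hW-v_t
\end{equation}
and
\begin{equation}\label{boch}
\begin{aligned}
-\cM Z={}&(p-1)\Theta^2+ph|\sS|^2+2ph'W\sigma-\big(p\mu+(2-p)v\mu'\big)W\Theta\\
&+(p-1)\big((\kappa+2)\mu'+v\mu''\big)W^2 .
\end{aligned}
\end{equation}
If $\mu=\kappa/(m-v)$, then $h=\kappa m/(m-v)$. In this case, with $\xi=W/(m-v)$ and
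$\Sigma=\sS+\xi\,\mathbf e\otimes\mathbf e$,
\begin{equation}\label{key}
-\cM Z_m=(p-1)Z_m^2+ph\Big(|\Sigma|^2-\frac{(\kappa+1)\xi}{n}\tr\Sigma\Big),
\qquad\tr\Sigma=(\kappa+1)\xi-Z_m .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{vZ} is \eqref{press}. Next, $\sA Dv=(p-1)\ba$ and $DW=pD^2v\,\ba$, so that
$\sA DW=p(\ba\cdot D)\ba$. It follows that
\[
Lv=(p-1)\Theta,\qquad(p-1)\ba\cdot DW=pW\sigma,\qquad LW=p|\sS|^2+p\,\ba\cdot D\Theta .
\]
Insert \eqref{press} into $\Theta_t=Lv_t$, $W_t=p\,\ba\cdot Dv_t$ and $\mu_t=\mu'v_t$. This gives
\begin{align*}
\cM\Theta&=(p-1)\Theta^2+p\kappa|\sS|^2,\\
\cM W&=pW\Theta-pv|\sS|^2-2pW\sigma,\\
\cM\mu&=(2-p)v\mu'\Theta-(p-1)\big((\kappa+2)\mu'+v\mu''\big)W .
\end{align*}
Since $\cM(\mu W)=\mu\cM W+W\cM\mu-2pv\mu'W\sigma$, we obtain \eqref{boch}.

For $\mu=\kappa/(m-v)$ we have
\begin{gather*}
\mu W=\kappa\xi,\qquad h'W=h\xi,\qquad\mu'W^2=\kappa\xi^2,\\
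v\mu'W=(h-\kappa)\xi,\qquad v\mu''W^2=2(h-\kappa)\xi^2 .
\end{gather*}
So the right side of \eqref{boch} equals
\[
(p-1)(\Theta-\kappa\xi)^2+h\big[p|\sS|^2+2p\xi\sigma+2(p-1)\xi^2+(p-2)\xi\Theta\big].
\]
The bracket is $p|\Sigma|^2+(p-2)\xi\tr\Sigma$. Now \eqref{key} follows from \eqref{ident}.
\end{proof}

Where $Z_m=0$, the large parenthesis in \eqref{key} is $|\Sigma|^2-\frac1n(\tr\Sigma)^2$. This
form is positive definite if and only if $N<n$, which explains condition \eqref{range}.

\subsection{Localization}
Put $X=W/\bar v$ and $G=X+|\sS|$.

\begin{lemma}\label{L:local}
Let $v$ and $Q$ be as in Proposition~\ref{P:LY}. Let $Z$ be as in Lemma~\ref{L:bochner}, with
$0\le\mu,h\le C_*/\bar v$. Suppose that, for some $c_*>0$ and $\Lambda_*\ge0$,
\begin{equation}\label{coerc}
\bar v\,\cM Z\le-c_*G^2\quad\text{at all regular points of $Q$ where }Z>\Lambda_*/T .
\end{equation}
If $(x_o,t_o)$ is regular, then $Z(x_o,t_o)\le\Lambda/T$, where $\Lambda$ depends only on
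$N,p,q,C_*,c_*,\Lambda_*$.
\end{lemma}

\begin{proof}
Let $(x_o,t_o)=(0,0)$. At regular points we have
\begin{equation}\label{l1}
vZ\le C_*X,\qquad\bar vZ\le CG .
\end{equation}
The first bound follows from \eqref{vZ} and $v_t\ge0$. The second follows from the first in
case (F), and from the definition of $Z$ in case (S). By the first bound, $Z_+$ becomes
continuous on $\overline Q$ if we set it equal to zero where $Dv=0$.

For $k\ge\max\{1,\Lambda_*\}$ consider
\[
\Psi=\frac k{t+T}+\frac{kR^p}{Td^p},\qquad d=\frac{R^2-|x|^2}R .
\]
As $\Psi(0,0)=2k/T$, it suffices to show that $Z_+\le\Psi$ for large $k$. If not, $Z_+-\Psi$ has
a positive maximum at a point of $Q$. This point is regular, and there $Z>\Psi>\Lambda_*/T$ and
$\cM Z\ge\cM\Psi$. At this point,
\[
|\Psi_t|\le\frac{Z^2}k,\qquad|D\Psi|\le\frac{CZ}d,\qquad|D^2\Psi|\le\frac{CZ}{d^2},\qquad
|D\sA|\le\frac{C|\sS|}{|Dv|}.
\]
With $\ell=\bar v/(d|Dv|)$, we deduce from \eqref{coerc} and \eqref{l1} that
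\begin{align*}
c_*G^2\le\bar v\,|\cM\Psi|
&\le\frac{\bar vZ^2}k+C\,vZ\big(X\ell^2+|\sS|\ell\big)+C\,\bar vZ\,X\ell\\
&\le C\Big(\frac{G^2}k+(X\ell)^2+G\,X\ell\Big).
\end{align*}
Now $Z>\Psi$ and \eqref{intr} give $d^{-p}\le\bar v^{\,2-p}Z/k$. Hence
$\ell^p\le\bar vZ/(kX)$, and so $X\ell\le Ck^{-1/p}G$. Since $G>0$, we arrive at
$c_*\le Ck^{-1/p}$, which is false for large $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:LY}}
We first obtain the estimate for one value of $m$, and then move $m$ towards $1$.

\emph{Step 1: a starting value.} In case (F) we allow $m=0$. Then $Z_0=-v_t/v\le0$, so the
estimate holds with $\Lambda=0$.

In case (S) take $\mu=\eps(1+v)$. Since $0<v\le1$ and $h\ge\kappa>0$, \eqref{boch} gives
\[
-\cM Z\ge p\kappa|\sS|^2-C\eps W|\sS|+(p-1)(\kappa+2)\eps W^2\ge c_*G^2
\]
for a small $\eps=\eps(N,p,q)$. So Lemma~\ref{L:local} applies to $Z$. If
$m\ge1+\kappa/\eps$, then $Z_m\le Z$, and the proposition holds for such $m$.

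\emph{Step 2: moving the pole.} Let $\theta=\sqrt{N/n}<1$. Fix $\delta\in(0,1)$ with
$2\delta\frac{\kappa}{\kappa+1}\le1-\theta$. Suppose the estimate holds for $m'$ with constant
$\Lambda'$. Let $m\in\mathcal I$ lie between $m'$ and $1$, with $|m-m'|\le\delta|1-m'|$. We prove
the estimate for $m$. Since $\delta$ depends only on $N,p,q$, finitely many such steps reach any
remaining $m\in\mathcal I$.

Let $T'=2^{-p}T$ and $Q'=(x_o,t_o)+Q_{R/2,T'}$. Every translate of $Q_{R/2,T'}$ with vertex in
$Q'$ lies in $Q$ and satisfies \eqref{intr}. So $Z_{m'}\le\Lambda'/T'$ at all regular points of
$Q'$. With $\xi=W/(m-v)$, both $\kappa\xi$ and $(\kappa+1)\xi$ are positive. Since
$|m'-v|\ge|m'-1|$,
\[
Z_m=Z_{m'}+\frac{m'-m}{m'-v}\,\kappa\xi\le\frac{\Lambda'}{T'}+\delta\kappa\xi .
\]
At a regular point of $Q'$ where $Z_m>2\Lambda'/T'$, it follows that
$Z_m\le2\delta\kappa\xi\le(1-\theta)(\kappa+1)\xi$. Equivalently,
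\begin{equation}\label{trace}
\tr\Sigma\ge\theta(\kappa+1)\xi>0 .
\end{equation}
By \eqref{key} and $(\tr\Sigma)^2\le N|\Sigma|^2$,
\[
-\cM Z_m\ge ph\Big(|\Sigma|^2-\frac{(\tr\Sigma)^2}{n\theta}\Big)\ge p(1-\theta)h|\Sigma|^2 .
\]
By \eqref{trace}, $|\xi|+|\sS|\le C|\Sigma|$. Moreover
$|1-m|\,\bar v\le|m-v|\le\max\{1,m\}\,\bar v$. Thus $\mu$ and $h$ are comparable to $1/\bar v$,
and $|\xi|$ is comparable to $X$, with constants depending on $m$. Hence \eqref{coerc} holds in
$Q'$ with $\Lambda_*=2\Lambda'$. Lemma~\ref{L:local}, applied in $Q'$, completes the proof.
\qed

\section{Proof of Theorem~\ref{T:liouville}}

\subsection{The Proof Begins}
Suppose first that $q=p-1$ or $(p-2)(q+1-p)<0$. Then the H\"older estimates of
\cite{BDL,BDLS,LS}, applied in $Q_R$ with $R\to\infty$, give the assertion. It remains to treat
$p=2$ and the mixed regimes. Assume for a contradiction that
$\mu^-=\essinf u<\mu^+=\essup u$.

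Let $p=2$. Changing the sign of $u$ if necessary, we may assume $\mu^+\ne0$. Apply
Proposition~\ref{P:known}(d) to the function $U^+$ from \eqref{trunc}. As $\essinf U^+=0$, we
find that $u(Rx,R^2t)\to\mu^+$ in measure on $Q_2$ as $R\to\infty$. After normalization,
Lemma~\ref{L:DG} gives $u\equiv\mu^+$, a contradiction.

From now on (F) or (S) holds, and $N<n$.

\subsection{Extreme Values Away From Zero}
Suppose that $\mu^+\ne0$ and $\mu^-\ne0$. Choose $k^-\le k^+$ in \eqref{trunc} so that both
$U^\pm$ are super-solutions. We use common structure constants for them. Then
$\max\{U^+,U^-\}\ge k$ for some $k>0$. So for every $R$, one of the two functions satisfies the
hypothesis of Proposition~\ref{P:known}(b). The same function does so along a sequence
$R\to\infty$. It is therefore at least $\eta$ in $Q_\infty$, although its infimum is zero.

\subsection{An Extreme Value at Zero: A Harnack Inequality}
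By a change of sign and \eqref{scale}, we are left with the case $\mu^-=0$, $\mu^+=1$. Let
$\hat u(x,t)=u(x,q|\gamma|^{2-p}t)$ and $v=\hat u^{1/\gamma}$. By Proposition~\ref{P:mono}, $v$ is
non-decreasing in $t$. Let $t_*=0$ in case (S), and $t_*=\sup\{t\le0:\hat u(\cdot,t)\not\equiv0\}$
in case (F). Put $Q_*=\R^N\times(-\infty,t_*)$.

Since $N<n$, we can fix $\vartheta\in(0,1)$ with $\vartheta(n-p)>N-p$. Then
\begin{equation}\label{subh}
\Delta_p|x|^{-\lambda}>0\quad\text{for }x\ne0,\qquad\text{where }
\lambda=\vartheta\,\frac{n-p}{p-1}.
\end{equation}

\begin{lemma}\label{L:family}
There are admissible pressures $v_j$, on open sets exhausting $Q_*$, with the following
properties. They are uniformly bounded on compact sets and converge to $v$ a.e. For each
$m\in\mathcal I$, the positive part of $Z_m$, computed for $v_j$ at its regular points, tends to
zero uniformly on compact subsets of $Q_*$.
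\end{lemma}

\begin{proof}
In case (S), Lemma~\ref{L:approx} and a diagonal argument provide $v_j$. Here $\bar v_j=1$, and
we apply Proposition~\ref{P:LY} with $T=R^p\to\infty$.

In case (F) we show that $v_j=v$ works. Since $\partial_t\beta(u)\le0$, for a.e.\ $t_1<t_*$ the
function $\hat u(\cdot,t_1)$ is a non-negative, non-trivial weak super-solution of the elliptic
$p$-Laplace equation. By the weak Harnack inequality \cite{Tr67}, it is at least some $c>0$ in
$B_1$. Compare it with $c(|x|^{-\lambda}-R^{-\lambda})$ in $B_R\setminus B_1$, and let
$R\to\infty$. Together with the monotonicity in time, this gives
$\hat u\ge c(1+|x|)^{-\lambda}$ for all $t\le t_1$. So $v$ is admissible in $Q_*$. By
\eqref{ident},
\[
v^{p-2}\le C(1+|x|)^{p\vartheta}\qquad\text{for }t\le t_1 .
\]
At any regular point with $t<t_1$, Proposition~\ref{P:LY} thus applies for all large $R$ with
$T=cR^{p(1-\vartheta)}$. Letting $R\to\infty$ gives $Z_m\le0$.
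\end{proof}

What matters in the next inequality is that $\vartheta<1$.

\begin{lemma}\label{L:harnack}
Let $V=|1-v|^{p-2}\in[0,\infty]$. For all $(x,t),(y,s)\in Q_*$ outside a null set, with $s<t$,
\begin{equation}\label{harnack}
V(y,s)\le C\,V(x,t)^{1-\vartheta}\Big(V(x,t)+\frac{|x-y|^p}{t-s}\Big)^{\vartheta},
\qquad C=C(p,q).
\end{equation}
\end{lemma}

\begin{proof}
Take two points at which $v_j\to v$. Fix $m\in\mathcal I$ with $m\ge\frac12$, and set
\[
w_j=|m-v_j|^{\frac{p-2}{p-1}},\qquad H_j=|m-v_j|^\gamma=w_j^{-\frac{n-p}p}.
\]
As functions of $v$, $w$ is increasing and $H$ is decreasing, in both regimes. At regular points,
\eqref{vZ} and $(p-1)H''/H'=-\kappa/(m-v)$ give
\[
w_t=m|\kappa|\Big(\frac{p-1}{|p-2|}\Big)^{p-1}|Dw|^p-vw'Z_m,\qquad
\Delta_pH=|H'|^{p-1}Z_m .
\]
On compact sets, $|m-v_j|$ lies between positive constants independent of $j$. By
Lemma~\ref{L:family}, at regular points and uniformly on compact sets,
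\begin{equation}\label{h1}
\partial_tw_j\ge c(p,q)|Dw_j|^p-o(1),\qquad\Delta_pH_j\le o(1)\qquad\text{as }j\to\infty .
\end{equation}

Restrict $w_j$ to the segment from $(z,s)$ to $(x,t)$, parametrized by time. At regular points,
by Young's inequality, its derivative is at least $-C(|x-z|/(t-s))^{p'}-o(1)$. At the other
points its lower right Dini derivative is non-negative, because $Dw_j=0$ there and $w_j$ is
non-decreasing in time. Hence, uniformly for bounded $z$,
\[
w_j(z,s)\le w_j(x,t)+C\Big(\frac{|x-z|^p}{t-s}\Big)^{\frac1{p-1}}+o(1).
\]
Let $w_o=\lim w_j(x,t)\in(0,\infty)$, and define $r$ by $r^p=(t-s)w_o^{p-1}$. For large $j$ we
obtain
\[
H_j(\cdot,s)\ge H_o:=(Cw_o)^{-\frac{n-p}p}\quad\text{on }\overline{B_r(x)} .
\]

On the annulus $r\le|z-x|\le R$ consider
$\Psi(z)=H_or^\lambda(|z-x|^{-\lambda}-R^{-\lambda})$. On its boundary, $H_j(\cdot,s)\ge\Psi$.
At an interior minimum of $H_j(\cdot,s)-\Psi$ we would have $DH_j=D\Psi\ne0$. Such a point is
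regular, and there $\Delta_pH_j\ge\Delta_p\Psi$. For large $j$ this contradicts \eqref{subh} and
\eqref{h1}. So $H_j(\cdot,s)\ge\Psi$ on the annulus. Letting $j\to\infty$ and then $R\to\infty$,
we find
\[
|m-v(y,s)|^\gamma\ge H_o\min\big\{1,(r/|x-y|)^\lambda\big\}.
\]
Raising this to the power $-\frac{p(p-1)}{n-p}$ gives \eqref{harnack} with $|m-v|^{p-2}$ in
place of $V$. The constant does not depend on $m$, and we let $m\to1$.
\end{proof}

\subsection{The Proof Concluded}
\emph{Case} (F). Since $\mu^+=1$ and $p>2$, we have $\essinf_{Q_*}V=0$. Let $R\to\infty$ through
the integers. For a.e.\ $(y,s)\in Q_2$ and every $(x,t)$ outside the null set, \eqref{harnack}
gives
\[
\limsup_{R\to\infty}V(Ry,R^ps)\le C\,V(x,t)^{1-\vartheta}\big(V(x,t)+|y|^p/|s|\big)^\vartheta .
\]
We can make $V(x,t)$ arbitrarily small. Hence $\hat u(Ry,R^ps)\to1$ a.e.\ in $Q_2$.
Lemma~\ref{L:DG} now gives $\hat u\equiv1$ in $Q_\infty$, contrary to $\mu^-=0$.

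\emph{Case} (S). Since $\mu^-=0$, we can fix $(x,t)$ outside the null set with $V(x,t)<\infty$.
The function $U=\min\{1-\hat u^q,\frac12\}$ is a super-solution of the form \eqref{trunc}, and
$U\ge c(1-v)=cV^{-1/(2-p)}$.

Let $A\ge1$. For $s\le\min\{2t,-|x|^p\}$ define $R$ by $R^p=A|s|$. By \eqref{harnack}, for
a.e.\ such $s$,
\[
U(\cdot,s)\ge cA^{-\frac{\vartheta}{2-p}}\quad\text{a.e.\ in }K_R,
\]
with $c$ independent of $A$ and $s$. As $\vartheta<1$, we can fix $A$ so large that the right
side exceeds $k:=(\nu A)^{-1/(2-p)}$, where $\nu$ is from Proposition~\ref{P:known}(c). Since
$\nu k^{2-p}R^p=|s|$, that proposition gives $U\ge k/2$ in $K_{R/2}\times(s,0]$. Letting
$s\to-\infty$, we find $U\ge k/2$ in $Q_\infty$, contrary to $\mu^+=1$. \qed

\section{Proof of Theorem~\ref{T:holder}}

After a linear change of the time variable we may assume $C_o=1$.

\subsection{Reduction of Oscillation}
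We claim that there are $\lambda_*\in(1,2]$ and $r\in(0,1)$, depending only on $N,p,q$, such that
every solution in $Q_1$ with $C_1\le\lambda_*$ satisfies
\begin{equation}\label{red}
|u|\le1\ \text{ in }Q_1\quad\Longrightarrow\quad\essosc_{Q_r}u\le\tfrac14 .
\end{equation}
Otherwise there are counterexamples $u_j$ with $\lambda_*=1+1/j$ and $r=1/j$. The functions
$u_j(x/j,t/j^p)$ are solutions in $Q_j$, with oscillation greater than $\frac14$ on $Q_1$. By
Lemma~\ref{L:compact} and a diagonal argument, a subsequence converges a.e.\ to a bounded
solution of \eqref{proto} in $Q_\infty$. This limit is constant by Theorem~\ref{T:liouville}.
By Lemma~\ref{L:DG} the convergence is uniform on $Q_1$, a contradiction.

\subsection{Iteration Near Zero and Away From Zero}
We distinguish the same two situations as in \cite{BDLS}. Let $|u|\le1$ in $Q_1$. Choose
$\delta\in(0,r]$ with $\tau:=2^{p-1-q}\delta^p\le r^p$. By \eqref{scale}, the functions
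$u_j(x,t)=2^ju(\delta^jx,\tau^jt)$ solve equations of the same class.

Suppose $|u_j|\le1$ in $Q_1$. By \eqref{red}, one of the following holds.
\begin{itemize}
\item $|u_j|\le\frac12$ in $Q_r$. Then $|u_{j+1}|\le1$ in $Q_1$, and we continue.
\item $u_j$ has one sign and $\frac14\le|u_j|\le1$ in $Q_r$. Then $\beta(u_j)$ solves in $Q_r$ an
equation with $q=1$, whose structure constants depend only on $p$ and $q$.
Proposition~\ref{P:known}(a) gives $\essosc_{Q_\varrho}u_j\le C\varrho^{\alpha_1}$ for all
$\varrho\le1$, and we stop.
\end{itemize}
Note that $Q_{\delta^i,\tau^i}\subset Q_{r^i}$. So, whether or not the process stops,
\[
\essosc_{Q_{\delta^j,\tau^j}}u\le C\max\big\{\tfrac12,r^{\alpha_1}\big\}^j
\qquad\text{for all }j\ge0 .
\]
Therefore $\essosc_{Q_\varrho}u\le C\varrho^\alpha$ for $\varrho\le1$, where $C$ and
$\alpha\in(0,1)$ depend only on $N,p,q$.

Finally, let $u$ and $\mathcal K$ be as in the theorem, and let $t_2\le t_1$. Apply the last
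estimate after the scaling \eqref{scale} with vertex $(x_1,t_1)$, $k=M$ and
$\varrho=\frac12\dist_p(\mathcal K;\Gamma)$. This gives \eqref{holder}. \qed

\section{Proof of Theorem~\ref{T:counter}}

If \eqref{range} fails, then (F) or (S) holds and $N\ge n>p$. For $t<0$, the function
$u=f(|x|(-t)^{-1/p})$ solves \eqref{proto} if
\begin{equation}\label{ode}
\big(r^{N-1}|f'|^{p-2}f'\big)'=\tfrac1p\,r^N(f^q)' .
\end{equation}
It suffices to find a bounded, non-negative, monotone and non-constant distributional solution
$f\in C^1[0,\infty)$ with $rf'$ bounded. Indeed, set $u=f(\infty)$ for $t\ge0$. Then
$u\in C(\R;L^{q+1}_{\rm loc})$, and $|Du|\le C/|x|\in L^p_{\rm loc}$ because $p<N$. So $u$ is a
weak solution across $t=0$. Its oscillation on every $Q_R$ equals $|f(\infty)-f(0)|$. In our
examples $\inf f=0$, and \eqref{scale} normalizes $\sup f$ to $1$.

\subsection{The Phase Plane}
As is customary for self-similar profiles, cf.\ \cite{AG,BV}, we pass to an autonomous system. Let
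\[
X=\frac{rf'}f,\qquad Y=\frac qp\,r^2f^{q-1}|f'|^{2-p},\qquad a=\frac{N-p}{p-1},
\]
and let a dot denote differentiation in $s=\log r$. Then \eqref{ode} becomes
\begin{equation}\label{LV}
\dot X=X\Big(\frac Y{p-1}-X-a\Big),\qquad
\dot Y=Y\Big(2+(q-1)X+\frac{2-p}{p-1}(Y-N+1)\Big).
\end{equation}
Conversely, an orbit with $X\ne0$ and $Y>0$ defines a positive solution of \eqref{ode} through
$Y=\frac qpr^pf^{q+1-p}|X|^{2-p}$. Indeed, $\dot Y/Y+(p-2)\dot X/X=p+(q+1-p)X$, so that
$rf'/f=X$. Both axes are invariant. Put
\[
\omega=Y-q(X+a),\qquad b=\frac{(p-2)(q+1-p)}{(p-1)^2}(N-n)\ge0 .
\]
A direct computation from \eqref{LV} gives
\begin{equation}\label{omega}
\begin{gathered}
\dot\omega=\Big(\frac{2-p}{p-1}Y-X\Big)\omega-bY,\\
\frac{\dot X}X=\frac\omega{p-1}-\frac{X+a}\gamma,\qquad
\frac{\dot Y}Y=-\frac X\gamma+\frac{2-p}{p-1}\,\omega-b .
\end{gathered}
\end{equation}
In particular, the inequality $\omega<0$ persists as $s$ increases.

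If $N=n$, the line $\omega=0$ is invariant and $-a/\gamma=p/(p-2)$. It yields a constant multiple
of
\[
\big(1+r^{\frac p{p-2}}\big)^\gamma\ \text{ in case (F)},\qquad
\big(1-r^{\frac p{p-2}}\big)_+^\gamma\ \text{ in case (S)},
\]
and these profiles have the required properties. This case of the theorem is due to
\cite[Theorem~1.2]{CHKL}. From now on $N>n$, that is, $b>0$.

\subsection{The Case (F)}
The equilibrium $(-a,0)$ of \eqref{LV} has eigenvalues $a>0$, along the $X$-axis, and
$p-(q+1-p)a<0$. Take the branch of its stable manifold in $\{Y>0\}$, on its maximal interval
$(s_o,\infty)$. Along it $X<0$.

If $X<-a$ at some time, then $X$ decreases from then on and cannot tend to $-a$. So
$-a\le X<0$. If $\omega<0$ at some time, then $\dot\omega\le\frac a2\omega<0$ for large $s$,
contrary to $\omega\to0$. So $\omega\ge0$, and \eqref{omega} gives $\dot Y\le-bY$. Moreover,
\eqref{LV} gives $\dot Y\le-cY^2$ for large $Y$. Hence $s_o>-\infty$, and $Y\to\infty$ as
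$s\downarrow s_o$.

Since $X$ is bounded, $f$ has a finite positive limit at $r_o=e^{s_o}$. Since $Y\to\infty$ and
$p>2$, we have $f'(r_o+)=0$. Extend $f$ by the constant $f(r_o+)$ to $[0,r_o]$. The result is a
$C^1$ solution of \eqref{ode} that decreases to zero and satisfies $|rf'|\le af$.

\subsection{The Case (S)}
Use $y=1/X$ and the variable $\tau$ with $\mathrm d\tau=X\dd s$, so that $f$ is a multiple of
$e^\tau$. With $\widetilde Y=yY=q+y(\omega+qa)$, we obtain from \eqref{omega} the polynomial system
\[
\frac{\mathrm dy}{\mathrm d\tau}=y\Big(\frac{1+ay}\gamma-\frac{y\omega}{p-1}\Big),\qquad
\frac{\mathrm d\omega}{\mathrm d\tau}=\Big(\frac{2-p}{p-1}\widetilde Y-1\Big)\omega-b\widetilde Y .
\]
Let $\delta=1-\frac{(2-p)q}{p-1}>0$. The point $(y,\omega)=(0,-bq/\delta)$ is a saddle with
eigenvalues $1/\gamma$ and $-\delta$. On the branch of its unstable manifold in $\{y>0\}$, $y$ is
comparable to $e^{\tau/\gamma}$ as $\tau\to-\infty$. Hence $s=\int y\dd\tau$ has a finite limit
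$s_o$. As $s\downarrow s_o$, we have $f\to0$, and also $rf'=f/y\to0$ because $\gamma>1$.

Near $s_o$ we have $X>0$, $Y>0$ and $\omega<0$, and these inequalities persist. Therefore
$\dot X\le-aX/\gamma$ and $Y<q(X+a)$. So the orbit exists for all $s>s_o$, and $X$ decays
exponentially. Thus $f$ increases to a finite limit and $rf'$ is bounded. Extending $f$ by zero
to $[0,e^{s_o}]$ gives the required profile. \qed

\appendix
\section{Approximation by Positive Solutions}

In case (S) the solution may have a free boundary. The following lemma allows us to avoid it.

\begin{lemma}\label{L:approx}
Let $0\le u\le1$ solve \eqref{proto} in $Q_\infty$ and be non-decreasing in $t$. For every $R>0$
there are solutions $u_\eps$ in $Q_R$, non-decreasing in $t$ and with $\eps\le u_\eps\le1$, such
that $u_\eps\to u$ in $L^1(Q_R)$ along a sequence $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Let $B=B_R$.

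\emph{Step 1: comparison.} Let $u_1,u_2\in L^p(I;W^{1,p}(B))$ be bounded solutions with
\begin{equation}\label{lateral}
\big(u_1(t)-u_2(s)\big)_+\in W_0^{1,p}(B)\quad\text{for a.e.\ }t<s .
\end{equation}
We claim that $u_1\le u_2$ if this holds initially. The argument is that of Otto \cite{Otto},
restricted to $t<s$. Let $\chi_\delta(z)=\min\{z_+/\delta,1\}$, and let
$0\le\psi\in C_c^\infty(I^2\cap\{t<s\})$. Apply Lemma~\ref{L:chain} to $u_1$ with
$\Phi=\psi\chi_\delta(z-u_2(s))$ and $k=u_2(s)$. Apply it to $u_2$ with
$\Phi=-\psi\chi_\delta(u_1(t)-z)$ and $k=u_1(t)$. Add the results, use the monotonicity of $\ba$,
and let $\delta\to0$:
\[
\iiint(\psi_t+\psi_s)\big(\beta(u_1(t))-\beta(u_2(s))\big)_+\ge0 .
\]
Take $\psi=\varphi(t)\rho_h(s-t)$, with a mollifier $\rho_h$ supported in $(0,h)$. As $h\to0$,
we find that $\int_B(\beta(u_1)-\beta(u_2))_+\dd x$ is non-increasing. This proves the claim.

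\emph{Step 2: construction.} Since $\partial_t\beta(u)\ge0$, we can choose $t_1<-R^p$ such that
$u(\cdot,t_1)\in W^{1,p}(B)$ is a weak sub-solution of the elliptic $p$-Laplace equation. Let
$I=(t_1,0)$ and
\[
g_\eps(x,t)=\frac1\eps\int_{t-\eps}^t\max\big\{u(x,\max\{s,t_1\}),\eps\big\}\dd s .
\]
Then $\eps\le g_\eps\le1$, $0\le\partial_tg_\eps\le1/\eps$, and $g_\eps\to u$ in
$L^p(I;W^{1,p}(B))$. The initial value $g_o=\max\{u(\cdot,t_1),\eps\}$ is again an elliptic
sub-solution.

Let $u_\eps$ solve \eqref{proto} in $B\times I$ with data $g_\eps$ on the parabolic boundary. Its
existence is standard. Indeed, $U=u_\eps^q$ has to solve $\partial_tU=\dvg(a(U)\ba(DU))$, where
$a$ is continuous and positive on $[\eps^q,1]$ and is extended by constants. With a frozen
coefficient this problem is solved by monotone operator theory \cite{Lions}, and Schauder's fixed
point theorem gives $U$. The weak maximum principle yields $\eps^q\le U\le1$.

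Apply Lemma~\ref{L:chain} with $\Phi=-(g_o-z)_+$ and $k=g_o$. Then $P\ge0$ vanishes initially, and
\[
\frac{\mathrm d}{\mathrm dt}\int_BP\dd x=\int_B\ba(Du_\eps)\cdot D(g_o-u_\eps)_+\dd x
\le\int_B\ba(Dg_o)\cdot D(g_o-u_\eps)_+\dd x\le0 .
\]
So $u_\eps\ge g_o$. Since $g_\eps$ is non-decreasing in $t$, Step 1 applies to $u_\eps(t)$ and
$u_\eps(t+h)$ for $h>0$. Thus $u_\eps$ is non-decreasing in $t$.

\emph{Step 3: convergence.} Apply Lemma~\ref{L:chain} with $\Phi=z-g_\eps$ and $k=0$. Here
$P_t\le0$, and hence
\[
\iint_{B\times I}|Du_\eps|^p\le C|B|+C\iint_{B\times I}|Dg_\eps|^p\le C .
\]
By Lemma~\ref{L:compact}, a subsequence converges in $L^1(B\times I)$ to a solution $\tilde u$,
and $\tilde u-u\in L^p(I;W_0^{1,p}(B))$. For $\zeta\in C_c^\infty(B)$ the equation gives,
uniformly in $\eps$,
\[
\Big|\int_B\big[\beta(u_\eps(t))-\beta(g_o)\big]\zeta\dd x\Big|\le C(t-t_1)^{1/p}.
\]
As $\tilde u\in C(\bar I;L^1(B))$, it follows that $\tilde u(t_1)=u(t_1)$. Because $u$ is
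non-decreasing, both pairs $(\tilde u,u)$ and $(u,\tilde u)$ satisfy \eqref{lateral}. By Step 1,
$\tilde u=u$.
\end{proof}

\end{document}
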